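\documentclass{article}
\usepackage[left=3.3cm,right=3.3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\w}{\mathfrak w}
\newcommand{\bW}{\overline W}
\newcommand{\tD}{\widetilde D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{quA}[thmA]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
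\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Infinite torsion groups of type $\FP_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinite torsion groups of type $\FP_\infty$, which settles the homological form of the Burnside problem. For every odd prime $p$ we obtain continuum many infinite simple $p$-groups of type $\FP_\infty$ whose proper subgroups are all finite cyclic. We also construct torsion-free groups of type $\FP_\infty$ and infinite cohomological dimension whose proper subgroups are all cyclic, and we show that a generic limit of torsion-free hyperbolic groups is of type $\FP_\infty$. The method is small cancellation with homological control, where the relators are randomly coloured cycles of high dimension.
\end{abstract}

\section{Introduction}

A group $G$ is \emph{of type $\FP_n$} if the trivial $\Z G$-module $\Z$ has a projective resolution that is finitely generated up to degree $n$, and \emph{of type $\FP_\infty$} if this holds for all $n$. Type $\FP_1$ is finite generation. Finitely presented groups are of type $\FP_2$, but not conversely \cite{BB}. Finite groups satisfy all of these conditions, so each of them gives a version of the Burnside problem. We consider the one with the strongest hypothesis.

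\begin{quA}\label{q}
Is every torsion group of type $\FP_\infty$ finite?
\end{quA}

For type $\FP_1$, counterexamples go back to Golod \cite{Gol}. An infinite finitely presented torsion group was found only this year \cite{OAa}; it is a Steinberg group, and is virtually a residually finite $2$-group \cite{OAb}. This disposes of type $\FP_2$. As far as we know, no infinite torsion group has been shown to be of type $\FP_3$. Every countable group embeds in a group of type $\FP_\infty$ \cite[Theorem A.1]{BM}, see also \cite{OAc}, but these results do not produce torsion groups. We answer Question \ref{q} negatively.

\begin{thmA}[Theorem \ref{thm:monsters}]\label{A}
Let $p$ be an odd prime. Every torsion-free non-elementary hyperbolic group has continuum many pairwise non-isomorphic infinite simple quotients of type $\FP_\infty$ in which every proper subgroup is a finite cyclic $p$-group.
\end{thmA}

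There is a torsion-free counterpart. Brown and Geoghegan showed that Thompson's group $F$ is of type $\FP_\infty$ and has infinite cohomological dimension \cite{BG}. By a theorem of Kropholler, no torsion-free group in his class $\mathbf H\mathfrak F$ has both properties \cite{Kro}. In $F$, and in all later examples that we know of, the dimension is witnessed by free abelian subgroups. On the other hand, Fournier-Facio and Sun built infinite-dimensional torsion-free groups whose proper subgroups are cyclic, but these are not of type $\FP_2$, even rationally \cite[Remark 4.5]{FFS}. The two phenomena can be combined.

\begin{thmA}[Theorem \ref{thm:monsters}]\label{B}
There are continuum many pairwise non-isomorphic torsion-free simple groups of type $\FP_\infty$ and infinite cohomological dimension in which every proper subgroup is cyclic.
\end{thmA}

The finiteness property does not depend on the subgroup structure. It is typical in the sense of Baire category, in the setting introduced by Champetier \cite{Cha}.

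\begin{thmA}[Corollary \ref{cor:generic}]\label{C}
In the closure of the torsion-free non-elementary hyperbolic groups in the space of marked groups on $n\geq2$ generators, the groups of type $\FP_\infty$ and infinite cohomological dimension form a comeagre set.
\end{thmA}

A group has Bader and Sauer's property $[T_n]$ if its cohomology with arbitrary unitary coefficients vanishes in degrees $1,\dots,n$. The main examples are lattices in $p$-adic simple groups of rank greater than $n$, see \cite{BS}. For our groups there is no bound on $n$.

\begin{thmA}[Theorem \ref{thm:game}]\label{D}
The groups in Theorems \ref{A} and \ref{B} can be chosen to be acyclic and to have property $[T_n]$ for every $n$.
\end{thmA}

The groups in Theorems \ref{A} and \ref{B} are not finitely presented, and we obtain no bound on the exponent. In particular we do not decide whether there is an infinite torsion group of type $\mathrm F_\infty$.

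\medskip

Our starting point is the idea of \cite{FFS}. If each step of an iterated small cancellation construction $G_0\to G_1\to\cdots$ is chosen for its effect on homology, then the homology of the limit $G$ can be prescribed while other steps make $G$ a monster. In \cite{FFS} the steps preserve homology. We add steps that destroy it: $G$ is of type $\FP_\infty$ provided that each $H_k(G_i;\Z G)$, $k\geq1$, dies in a single later group $G_j$. The difficulty is that $G_j$ must be fixed before we know which cycles later relations will create. We build into $G_j$ a finite complex of dimension $k+1$. Given any later $k$-cycle, we fill it with a chain that has no short essential loops, and map this chain to the fixed complex by a random colouring. The long loops of the chain then form a small cancellation family, and once they are killed the cycle is a boundary.

Several other ideas are borrowed. Brown and Leary used graphical small cancellation to produce acyclic kernels, and thereby groups of type $\FP$ \cite{BL}. Random labellings controlled by a spectral radius come from Gromov's monsters \cite{Gro03,AD}, as does the use of expanders to force a spectral gap \cite{Gro03,Sil}. Our fillings are a variant of strict hyperbolization \cite{CD}, based on the Coxeter groups of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS03,JS06}. The averaging behind Theorem \ref{D} is modelled on square-summable cycles in thick buildings \cite{DJ}.

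\paragraph{Outline.} Section \ref{s:prelim} collects what we need on direct limits and small cancellation. Section \ref{s:random} treats random relators. Section \ref{s:step} contains the inductive step (Theorem \ref{thm:step}). The results above are deduced in Section \ref{s:app}, which uses only Section \ref{s:prelim} and the statement of Theorem \ref{thm:step}.

\section{Preliminaries}\label{s:prelim}

\subsection{Direct limits}

Hyperbolic groups have classifying spaces with finite skeleta, so they are of type $\FP_\infty$.

\begin{lemma}\label{lem:limit}
Let $G$ be the direct limit of epimorphisms $G_0\to G_1\to\cdots$ of groups of type $\FP_\infty$. Suppose that for all $i$ and all $k\geq1$ there is $j\geq i$ such that $H_k(G_i;\Z G)\to H_k(G_j;\Z G)$ is zero. Then $G$ is of type $\FP_\infty$.
\end{lemma}

\begin{proof}
By the Bieri--Eckmann criterion \cite[Theorem 1.3]{Bie}, the homology of a group of type $\FP_\infty$ commutes with direct products, and a finitely generated group $G$ is of type $\FP_\infty$ if $H_k(G;\prod\Z G)=0$ for all $k\geq1$ and all direct products. Now
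\[\textstyle H_k(G;\prod\Z G)=\varinjlim H_k(G_i;\prod\Z G)=\varinjlim\prod H_k(G_i;\Z G)=0.\qedhere\]
\end{proof}

\subsection{Tame quotients}

Fix an odd prime $p$. Let $\HH$ be the class of non-elementary hyperbolic groups in which the centralizer of every non-trivial element of finite order is a finite cyclic $p$-group. It contains the torsion-free non-elementary hyperbolic groups.

The condition on centralizers forces virtually cyclic subgroups to be cyclic. Indeed, a finite subgroup is a $p$-group and centralizes its centre, while an infinite one has no involution and no non-trivial finite normal subgroup. So a non-abelian hyperbolic group satisfying this condition lies in $\HH$. In a group in $\HH$, all non-trivial elements have cyclic centralizers, and a non-abelian subgroup is non-elementary and normalizes no non-trivial finite subgroup.

\begin{definition}
Let $G\in\HH$ and let $F\subset G$ be finite. A homomorphism $\varphi\colon G\to G'$ is \emph{$F$-tame} if $G'\in\HH$ and the following hold.
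\begin{enumerate}[label=(T\arabic*)]
\item If $g\neq1$ lies in $F$ or has finite order, then $\varphi(g)\neq1$ and $C_{G'}(\varphi(g))=\varphi(C_G(g))$.
\item Every element of finite order of $G'$ is conjugate to the image of an element of finite order.
\end{enumerate}
An \emph{$F$-tame quotient} is the target of an $F$-tame epimorphism.
\end{definition}

An $F$-tame map $\varphi$ followed by a $\varphi(F)$-tame map is $F$-tame, and tame maps preserve torsion-freeness. We may always enlarge $F$ so that it contains a non-trivial commutator and meets each of the finitely many conjugacy classes of elements of finite order. Then (T1) need only be checked on $F$, and $G'\in\HH$ follows from (T1), (T2) and hyperbolicity.

\begin{lemma}\label{lem:absorb}
Let $G\in\HH$, let $F\subset G$ be finite, and let $K_1,\dots,K_n\leq G$ be non-abelian. Then $G$ has an $F$-tame quotient onto which every $K_i$ surjects.
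\end{lemma}

\begin{proof}
For $n=1$ this is \cite[Theorem 3.1(i)--(v)]{FFS}, with trivial peripheral subgroup, applied to the suitable subgroup $K_1$ and a finite generating set of $G$; it goes back to \cite[Theorem 2]{Ols}. In general, add a non-trivial commutator from each $K_i$ to $F$ and iterate.
\end{proof}

\subsection{Geometric small cancellation}

We use the theory of Delzant and Gromov \cite{DG} in the form given by Coulon \cite{Cou14}. Let $G$ act properly and cocompactly on a proper geodesic $\delta$-hyperbolic space $S$. A subset is \emph{strongly quasiconvex} if it is $2\delta$-quasiconvex and its length metric exceeds the ambient metric by at most $8\delta$. The $\beta$-neighbourhood of an $\alpha$-quasiconvex set has this property when $\beta\geq\alpha+10\delta$.

A \emph{relation family} is a $G$-invariant set $\QQ$ of pairs $(\Pi,\Omega)$, with finitely many orbits, where $\Omega\subset S$ is closed and strongly quasiconvex, and $\Pi\lhd\Stab(\Omega)$ acts cocompactly on $\Omega$. Let $\Delta(\QQ)$ be the supremum of the diameters of $\Omega^{+5\delta}\cap\Omega'^{+5\delta}$ over distinct pairs, and let $\inj(\QQ)$ be the infimum of $d(x,gx)$ over all $x\in S$ and all non-trivial $g$ in the groups $\Pi$. Let $\overline G$ be the quotient of $G$ by all the groups $\Pi$.

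Attach a hyperbolic cone of radius $\rho$ to each $\Omega$ to obtain a space $\dot S$, and let $\overline S$ be its quotient by $\ker(G\to\overline G)$. Distinct apices are at least $2\rho$ apart. On $S$ we have $d_{\dot S}\leq d_S$, and $d_S\leq\pi\sinh(d_{\dot S}/2)$ whenever $d_{\dot S}<2\rho$ \cite[Sections 4 and 5]{Cou14}.

\begin{theorem}[{\cite[Section 6]{Cou14}, see also \cite[Theorem 4.8]{Cou18}}]\label{thm:coulon}
There are universal constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ such that the following hold whenever $\rho\geq\rho_0$, $\delta\leq\delta_0$, $\Delta(\QQ)\leq\Delta_0$ and $\inj(\QQ)\geq10\pi\sinh\rho$.
\begin{enumerate}[label=(\roman*)]
\item $\overline S$ is geodesic and $\delta_1$-hyperbolic, and $\overline G$ acts on it properly and cocompactly.
\item If $v$ is the apex over $\Omega$, then $\Stab(\bar v)\cong\Stab(\Omega)/\Pi$, and $B(v,\rho/2)/\Pi\to B(\bar v,\rho/2)$ is an isometry.
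\item If $x\in\dot S$ is at distance at least $\rho/10$ from the apices, then $B(x,\rho/20)\to B(\bar x,\rho/20)$ is an isometry, and non-trivial elements of $\ker(G\to\overline G)$ move $x$ by at least $\rho/20$.
\end{enumerate}
\end{theorem}

The next two consequences are of a standard kind.

\begin{proposition}\label{prop:sc}
There is a universal $\mu\in(0,1)$ with the following property. Let $G\in\HH$, let $S$ be a locally finite Cayley graph of $G$, let $F\subset G$ be finite, and let $r$ be sufficiently large. If $\inj(\QQ)\geq r$, $\Delta(\QQ)\leq\mu r$, and $\Pi=\Stab(\Omega)$ for all pairs in $\QQ$, then $G\to\overline G$ is $F$-tame.
\end{proposition}

\begin{proof}
Fix $\rho\geq\rho_0$ with $\rho/100>20\delta_1+\pi\sinh(30\delta_1)+1$, and $\mu\leq\Delta_0/(10\pi\sinh\rho)$. For $g\in F$, the midpoint of a geodesic $[x,gx]$ is moved by $g$ a uniformly bounded distance, and $C_G(g)$ acts cocompactly on the set of points moved at most that far. So $d(x,C_G(g))-d(x,gx)$ is bounded above on $S$. Rescale $S$ by $10\pi\sinh\rho/r$. For large $r$, Theorem \ref{thm:coulon} applies, each $g\in F$ moves the base vertex $x_0$ by at most $\delta_1$, and
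\begin{equation}\label{eq:cent}
d_S(x,C_G(g)x_0)\leq d_S(x,gx)+1\qquad(x\in S,\ g\in F).
\end{equation}
Thus $\overline G$ is hyperbolic, and the non-trivial elements of $F$ survive by (iii).

A finite subgroup of $\overline G$ moves some point $\bar x$ by at most $10\delta_1$. If $\bar x$ is within $\rho/2$ of an apex, the subgroup fixes that apex. Otherwise, by (iii), its elements have unique lifts that move $x$ by at most $10\delta_1$, and these lifts form a group. Apex stabilizers are trivial, so (T2) holds.

Let $1\neq g\in F$; it stabilizes no $\Omega$. Let $\bar h$ commute with $\bar g$. Multiplying on the left by the image of an element of $C_G(g)$, we make $d(\bar x_0,\bar h\bar x_0)$ minimal. Suppose that it exceeds $\rho/100$. The point $\bar y$ of $[\bar x_0,\bar h\bar x_0]$ at distance $\rho/100$ from $\bar x_0$ is moved at most $20\delta_1$ by $\bar g$. By (iii) the same holds for $g$ and the lift $y\in B(x_0,\rho/20)$. As $g$ preserves no cone, $y$ is within $20\delta_1$ of a point $x\in S$, and $d_S(x,gx)\leq\pi\sinh(30\delta_1)$. By \eqref{eq:cent}, $y$ is at distance less than $\rho/100$ from $C_G(g)x_0$, contrary to minimality. So $\bar h$ has a lift $h$ that moves $x_0$ by at most $\rho/100$ in $\dot S$, and $[g,h]=1$ by (iii). This proves (T1).
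\end{proof}

\begin{lemma}\label{lem:torsion}
Let $G\in\HH$, let $g\in G$, and let $F\subset G$ be finite. Then $G$ has a quotient in $\HH$ in which $g$ has finite order, the non-trivial elements of $F$ survive, and \emph{(T1)} holds for the elements of finite order of $G$.
\end{lemma}

\begin{proof}
We may assume that $\langle g\rangle$ is a maximal infinite cyclic subgroup. It is the stabilizer of a strongly quasiconvex neighbourhood $\Omega$ of itself. Let $\QQ$ consist of the translates of $(\langle g^n\rangle,\Omega)$. As $\langle g\rangle$ is malnormal, $\Delta(\QQ)$ is finite and independent of $n$. Choose a large $r$ with $\Delta(\QQ)\leq\mu r$. Then choose a power $n$ of $p$ such that $g^j$ moves every point by at least $r$ when $|j|\geq n/3$.

Non-trivial elements of finite order stabilize no translate of $\Omega$. So by the previous proof it remains to show that a non-trivial element $a$ of an apex stabilizer $\Stab(\bar v)\cong\Z/n$ has centralizer $\Stab(\bar v)$. Some power of $a$ is the image of $g^j$ with $n/3\leq j\leq2n/3$. By (ii) it rotates the cone by an angle of at least $\pi$, so it moves each point at distance $\rho/4$ from $\bar v$ by $\rho/2$. By hyperbolicity it fixes no other apex. Hence the centralizer of $a$ fixes $\bar v$.
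\end{proof}

\section{A random small cancellation theorem}\label{s:random}

A \emph{labelling} of a graph by a group $Q$ assigns elements of $Q$ to oriented edges, with inverse labels on opposite edges. The label of a path is the product of the labels of its edges. If $h$ is a random element of $Q$ with finitely many values, then $\Ex h\in\mathbb RQ$, and $\|\Ex h\|$ denotes its operator norm on $\ell^2(Q)$. For a cyclic subgroup $Q_0$, possibly trivial, $\ell^2(Q/Q_0)$ is weakly contained in $\ell^2(Q)$. Therefore
\begin{equation}\label{eq:prob}
\mathbb P(h\in aQ_0)\leq\|\Ex h\|\qquad\text{for all }a\in Q.
\end{equation}
The following is a version of the argument of \cite{Gro03,AD} that allows short cycles and dependent labels.

\begin{theorem}\label{thm:random}
For every $C\geq1$ there is $\eps>0$ with the following property. Let $Q\in\HH$, let $F\subset Q$ be finite, let $\kappa\in(0,1)$ and $c\geq0$, and let $T\ni1$ be a symmetric generating set with $|T|\leq\kappa^{-C}$. Suppose that for arbitrarily large $R$ we are given a finite graph $Y$, with at most $\kappa^{-\eps R}$ vertices, and a random labelling of $Y$ by $Q$ such that the following hold.
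\begin{enumerate}[label=(R\arabic*)]
\item Closed paths of length at most $2R$ have trivial label.
\item For $d(x,y)\leq R$, the label $h(x,y)$ of a geodesic from $x$ to $y$ satisfies $|h(x,y)|_T\leq d(x,y)+c$.
\item For $d(x,y)\leq R$ we have $\|\Ex h(x,y)\|\leq\kappa^{d(x,y)/C-C}$. The same bound holds conditionally on $h(x',y')$, if $d(x,y),d(x',y')\leq n$ and $d(x,x')\geq Cn$ for some $1\leq n\leq R$.
\end{enumerate}
Then, with probability tending to $1$ as $R\to\infty$, killing the labels of all closed paths of $Y$ gives an $F$-tame quotient of $Q$.
\end{theorem}

\begin{proof}
Put $\eta=1/(2C^2)$. By the stability of local quasigeodesics \cite[Chapter 5]{GH} there is $M=M(C)\geq1$ such that, in a $1$-hyperbolic geodesic space, an $M$-local $(1/\eta,3)$-quasigeodesic is an $(M,M)$-quasigeodesic and lies within Hausdorff distance $M$ of any geodesic with the same endpoints. Set
\[\ell_3=\frac{\mu R}{100M},\qquad \ell_2=\frac{\ell_3}{100C^3M^2},\qquad \ell_1=\frac{\ell_2}{100C^3M^2},\qquad \eps R=\frac{\ell_1}{100C}.\]
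Consider the following events, for vertices such that the values of $h$ are defined.
\begin{enumerate}[label=(E\arabic*)]
\item $|h(x,y)|\leq\eta\,d(x,y)$ for some $x,y$ with $d(x,y)\geq\ell_1$.
\item $h(x,y)=a\,h(x',y')\,b$, where $|a|,|b|\leq6M\ell_1$, both $d(x,y)$ and $d(x',y')$ lie in $[\ell_2/2M,\,2M\ell_2]$, and $d(x,x')\geq2CM\ell_2$.
\item $h(x,y)^{-1}a\,h(x,y)=b$, where $a\neq1$, $|a|,|b|\leq3CM\ell_2$, and $d(x,y)\geq\ell_3/2M$.
\end{enumerate}
A ball of radius $s$ in $Q$ has at most $\kappa^{-Cs}$ elements, and the equation in (E3) confines $h(x,y)$ to a coset of the cyclic group $C_Q(b)$. By \eqref{eq:prob}, (R3) and a union bound, the three events have probability at most $\kappa^{t-4\eps R-C}$, where $t$ is respectively
\[\frac{\ell_1}{2C},\qquad\frac{\ell_2}{2CM}-12CM\ell_1,\qquad\frac{\ell_3}{2CM}-6C^2M\ell_2 .\]
In each case $t\geq50\eps R$. So we may assume that none of the events occurs, and that $\ell_1\geq c+100\delta+1$, where $\delta$ is the hyperbolicity constant of the Cayley graph $S$ of $(Q,T)$.

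For each component of $Y$, let $\widetilde Y$ be the cover obtained by killing the closed paths of length at most $2R$, and let $\Pi$ be its deck group. We discard the components with $\Pi=1$. Non-trivial elements of $\Pi$ move every vertex by more than $2R$, so distances up to $R$ in $\widetilde Y$ agree with distances in $Y$. By (R1) the labels define a homomorphism $\Pi\to Q$ and an equivariant map $f$ from the vertices of $\widetilde Y$ to $Q$. By (R2) and the failure of (E1),
\[\eta\,d(x,y)-\ell_1\leq d(fx,fy)\leq d(x,y)+\ell_1\qquad\text{when }d(x,y)\leq R.\]
Rescaling by $1/\ell_1$ and using the choice of $M$, we find that the image of $f$ is $M\ell_1$-quasiconvex and that
\begin{equation}\label{eq:qi}
d(x,y)/M-M\ell_1\leq d(fx,fy)\leq Md(x,y)+M\ell_1\qquad\text{for all }x,y.
\end{equation}
So a non-trivial element of $\Pi$ moves every point of the image by at least $2R/M-M\ell_1$. Projection to the image increases distances by at most $3M\ell_1$, so that element moves every point of $S$ by at least $R/M$. In particular $\Pi$ embeds in $Q$. Let $\Omega$ be the closed $2M\ell_1$-neighbourhood of the image of $f$. It is strongly quasiconvex and unbounded, and $\Pi$ acts on it cocompactly.

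Let $\Omega'$ and $f'$ come from a second component, possibly the same one. Suppose that $\Omega^{+5\delta}\cap g\Omega'^{+5\delta}$ has diameter greater than $\ell_3$. We claim that the components coincide and $g\in\Pi$. There is a geodesic $[p_0,p_3]$ of length $\ell_3$ within $3M\ell_1$ of the images of both $f$ and $gf'$. Let $p_1,p_2$ be its points with $d(p_0,p_1)=d(p_2,p_3)=\ell_2$. Choose $x_j,x_j'$ with $fx_j$ and $gf'x_j'$ within $3M\ell_1$ of $p_j$. By \eqref{eq:qi}, for $\{i,j\}=\{0,1\},\{2,3\},\{0,3\}$, both $d(x_i,x_j)$ and $d(x_i',x_j')$ are within a factor $2M$ of $d(p_i,p_j)$.

Since (E2) fails, the images of $x_0,x_0'$ in $Y$ are less than $2CM\ell_2$ apart, and so are those of $x_3,x_3'$. Thus the components coincide. After translating the $x_j'$ by an element of $\Pi$ and changing $g$ within $g\Pi$, we have $d(x_0,x_0')<2CM\ell_2$ in $\widetilde Y$. Then $d(x_3,x_3')\leq5M\ell_3\leq R$, and hence also $d(x_3,x_3')<2CM\ell_2$. It follows that $a=(fx_0)^{-1}g(fx_0)$ and $b=(fx_3)^{-1}g(fx_3)$ have length at most $3CM\ell_2$. They are conjugate by $h(x_0,x_3)$. Since (E3) fails, $g=1$, which proves the claim.

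Therefore $\Stab(\Omega)=\Pi$, and the translates of the pairs $(\Pi,\Omega)$ form a relation family with $\inj\geq R/M$ and $\Delta\leq\ell_3\leq\mu R/M$. Proposition \ref{prop:sc} applies.
\end{proof}

As a first application we obtain a spectral bound that persists in all further infinite quotients. Call a tuple $(g_1,\dots,g_q)$ \emph{free} if the elements $g_1^{-1}g_j$, $j\geq2$, freely generate a free group.

\begin{corollary}\label{cor:gap}
For every $C_1\geq1$ there is $\alpha>0$ such that the following holds for all large $q$. Let $Q\in\HH$ have a symmetric generating set $T\ni1$ with $|T|\leq q^{C_1}$, and let $F\subset Q$ be finite. Then $Q$ has an $F$-tame quotient $P$ such that $\frac1q\sum_j g_j$ has norm at most $q^{-\alpha}$, for every free tuple $(g_j)\in T^q$ of $Q$ and in every unitary $P$-module without non-zero invariant vectors.
\end{corollary}

\begin{proof}
For a free tuple, $\frac1q\sum g_j$ has norm $2\sqrt{q-1}/q\leq\kappa:=q^{-1/3}$ on $\ell^2(Q)$ \cite{Kes}. Let $\eps$ be given by Theorem \ref{thm:random} for $C=3C_1$. Choose $d\in[q^{\eps/20},q^{\eps/10}]$ such that $d-1$ is a prime congruent to $1$ modulo $4$. By \cite{LPS} there are arbitrarily large connected bipartite $d$-regular graphs $\Theta$, of girth at least $3R:=\log_d|\Theta|$, whose Markov operator $\mathsf A$ has second eigenvalue at most $2/\sqrt d$.

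Let $Y$ consist of one copy of $\Theta$ for each free tuple in $T^q$. Label its edges, oriented from side $0$ to side $1$, by independent uniformly chosen entries of that tuple. The hypotheses of Theorem \ref{thm:random} hold for large $R$, because $h(x,y)$ is a product of $d(x,y)$ independent labels and disjoint geodesics are independent. So some labelling gives a tame quotient. By the law of large numbers we may also assume that, in each copy, the labels of edges are equidistributed up to a factor $1+o(1)$, and likewise the pairs of labels of distinct edges meeting on a given side. Enlarging $F$ keeps the groups $\langle g_1^{-1}g_j: j\geq 2\rangle$ non-abelian. By Lemma \ref{lem:absorb} we pass to a further tame quotient $P$ onto which they all surject.

Let $U$ be a unitary $P$-module and fix a tuple. Closed paths have trivial label in $P$, so there is a function $u$ from the vertices of $\Theta$ to $P$ with $u(y)=u(x)g_j$ for each edge $xy$ labelled $g_j$. Let $\mathsf M$ be the self-adjoint operator on $U\oplus U$ with off-diagonal entries $\frac1q\sum g_j$ and its adjoint. For $\xi=(\xi_0,\xi_1)$, put $\Phi(x)=u(x)\xi_s$ when $x$ is on side $s$. Up to factors $1+o(1)$, the mean of $\|\Phi(x)-\Phi(y)\|^2$ over edges is $\langle(1-\mathsf M)\xi,\xi\rangle$, and its mean over non-backtracking paths of length two is $\langle(1-\mathsf M^2)\xi,\xi\rangle$. Since $1-\mathsf A^2\leq(1+2/\sqrt d)(1-\mathsf A)$, the second mean is at most $(1+2/\sqrt d)/(1-1/d)$ times the first. Hence
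\[1-\mathsf M^2\leq(1+3/\sqrt d)(1-\mathsf M),\]
and the spectrum of $\mathsf M$ lies in $[-1,3/\sqrt d]\cup\{1\}$. If it contains $1$, an eigenvector satisfies $g_j\xi_1=\xi_0$ for all $j$, so $\xi_1\neq0$ is $P$-invariant. Otherwise, as the spectrum is symmetric, $\|\mathsf M\|\leq3/\sqrt d\leq q^{-\eps/50}$.
\end{proof}

\section{Killing homology classes}\label{s:step}

We now come to the inductive step. The point is that $P$ does not depend on $Q$ or on $z$.

\begin{theorem}\label{thm:step}
Let $H\in\HH$, let $F\subset H$ be finite, and let $k\geq1$. Then $H$ has an $F$-tame quotient $P$ with property \emph{(T)} such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $Q\in\HH$ be any quotient of $P$, let $F'\subset Q$ be finite, and let $z\in H_k(H;\Z Q)$. Then $Q$ has an $F'$-tame quotient $\overline Q$ such that $z$ maps to zero in $H_k(P;\Z\overline Q)$.
\item The map $H_k(H;U)\to H_k(P;U)$ is zero if $U=\Z$, and if $U$ is a unitary $P$-module.
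\end{enumerate}
\end{theorem}

The proof occupies the five subsections below.

\subsection{Chambers}

By \cite[Corollary 19.2]{JS06}, see also \cite{JS03}, there is a finite orientable $k$-dimensional pseudomanifold $L$ that is flag and has no induced $4$-cycle. Let $V$ be its vertex set. We regard simplices, including the empty one, as subsets of $V$, and we fix a $k$-simplex $I$. The constants $C_1,C_2,\dots$ depend only on $L$.

Let $W=\langle s_v:v\in V\rangle$ be the right-angled Coxeter group of $L$. For $J\subset V$ let $r_J\colon W\to W_J$ be the retraction onto the standard subgroup. The Cayley graph of $W$ is the $1$-skeleton of a CAT(0) cube complex, the Davis complex \cite{Dav}, and each wall has a type in $V$. A vertex \emph{touches} a wall if it lies on a dual edge. Cosets $gW_J$, half-spaces, and the set of vertices touching a wall are convex. Finitely many pairwise intersecting convex sets have a common vertex (Helly's property). A vertex $g$ has a \emph{gate} in each non-empty convex set. The gate lies on a geodesic from $g$ to any vertex of the set, and a wall that separates $g$ from its gate separates $g$ from the set.

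Let $\A$ consist of the singletons and the non-adjacent pairs in $V$. If $v\neq w$ are non-adjacent, then
\begin{equation}\label{eq:simplex}
\bigcap\{V\setminus A : A\in\A,\ A\cap\{v,w\}\neq\emptyset\}\quad\text{is a simplex.}
\end{equation}
Indeed this is the set of common neighbours of $v$ and $w$, and $L$ has no induced $4$-cycle.

Put $m=(k+2)|V|^2$. A reduced word of length $k+2$ contains two distinct non-adjacent letters. So a reduced word of length $m$ can be cut into two parts that both contain $v$ and $w$, for some non-adjacent $v\neq w$.

A \emph{chamber system} is a set $\mathcal C$ with an equivalence relation $\sim_\tau$ for each simplex $\tau$ of $L$, where $\sim_\emptyset$ is equality and $\sim_\tau$ becomes coarser as $\tau$ grows. Its realization $|\mathcal C|$ is the order complex of the poset of pairs ($\tau$, $\tau$-class). We call such a pair a vertex of type $\tau$. The vertices of type $\emptyset$ are the chambers, and those of type $\{v\}$ are the \emph{panels}. The realization is a union of copies of the cone $K$ over the barycentric subdivision of $L$, one for each chamber.

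A function $\zeta$ on a finite chamber system is \emph{balanced} if its sum over each panel is zero. Let $[K]$ be the cone over the fundamental cycle of $L$. Each simplex of the boundary of $c\times[K]$ depends only on a panel of $c$, so $\sum_c\zeta(c)\,c\times[K]$ is then a $(k+1)$-cycle. The link of a vertex $o$ of type $I$ is a union of subdivided $k$-simplices, one for each chamber in $o$, which we orient by types. Deleting the simplices that contain $o$ gives the following.

\begin{lemma}\label{lem:balanced}
If $\zeta$ is balanced, then its restriction to the chambers in $o$ is a $k$-cycle of $\Lk(o)$ that bounds in $|\mathcal C|\setminus\{o\}$. The same holds with local coefficients on $|\mathcal C|\setminus\{o\}$, if values are transported to the panel before they are summed. \qed
\end{lemma}

\subsection{The group $P$}

Take a finite simplicial complex of dimension at most $k$ that is homotopy equivalent to the $k$-skeleton of a $K(H,1)$. Enlarge each maximal simplex to a $k$-simplex using new vertices, and subdivide barycentrically. The result $B$ is connected, flag and purely $k$-dimensional. Its vertices have types in $I$, so that each $k$-simplex $b\in B^{(k)}$ has one vertex $b_i$ of each type $i$. The map $B\to K(H,1)$ is surjective on $\pi_1$, and on $H_k$ with coefficients in any $H$-module.

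Let $q$ be a large integer, depending only on $B$ and $L$, and put
\[E=(\Z/2)^V\times(\Z/(q+1))^{\A}.\]
We call the coordinates in the first factor \emph{parities}, and the others \emph{colours}. Let $E_v\leq E$ be the subgroup supported on the parity $v$ and the colours $A\ni v$. For a simplex $\tau$ the sum $E_\tau=\sum_{v\in\tau}E_v$ is direct. Make $B^{(k)}\times E$ a chamber system by
\[(b,e)\sim_\tau(b',e')\iff e'-e\in E_\tau\ \text{ and }\ b_i=b_i'\text{ for all }i\in I\setminus\tau.\]
Let $X$ be its realization, let $o$ be the vertex $B^{(k)}\times E_I$ of type $I$, and let $X^-$ be the full subcomplex on the other vertices. Up to subdivision, $\Lk(o)$ is obtained from $B$ by replacing each vertex of type $i$ with $|E_i|$ copies. So it is connected and retracts onto $B$, and $X^-$ is connected. Attach to $X^-$ the mapping cylinder of $\Lk(o)\to B\to K(H,1)$. Call the result $\widehat X$, and put $P_0=\pi_1\widehat X$.

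\begin{lemma}\label{lem:P0}
The homomorphism $H\to P_0$ is $F$-tame.
\end{lemma}

\begin{proof}
The group $P_0$ is the fundamental group of a complex of groups over $X$ whose only non-trivial local group is $H$, at $o$. Give $K$ its usual cubical structure. The link of a vertex of type $\tau$ is then the join of $\Lk_L(\tau)$ with a complex $\Sigma$ whose maximal simplices are the chambers of the given $\tau$-class. This $\Sigma$ is obtained from the link of a possibly empty simplex of $B$ by multiplying vertices and joining with discrete sets, so it is flag. The link in the local development at $o$ is a cover of a flag complex, so it is flag too. By \cite[Theorem III.$\mathcal C$.4.17]{BH} the complex of groups is developable, and its development $\widetilde X$ is a CAT(0) cube complex.

As $L$ has no induced $4$-cycle, the Davis complex becomes CAT($-1$) when its cubes are replaced by small regular hyperbolic cubes \cite[4.2.C]{Gro87}. Give $K$ the induced metric. Its mirrors meet at right angles. So each vertex link of $\widetilde X$ is obtained from a link in the Davis complex by replacing a round join factor with an all-right flag complex, and is CAT(1). Hence $\widetilde X$ is CAT($-1$) for this metric, and its $1$-skeleton is hyperbolic.

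The action of $P_0$ on $\widetilde X$ is cocompact. It is free away from the vertices over $o$, whose stabilizers are the conjugates of $H$. Each edge lies in finitely many squares, and an embedded loop of length $n$ bounds a non-singular disc diagram with at most $n^2$ squares. So each edge lies in only finitely many such loops, that is, the $1$-skeleton is fine. Thus $P_0$ is hyperbolic relative to $H$ \cite{Bow}, and hence hyperbolic \cite[Corollary 2.41]{Osi}. Elements of finite order fix a point, which gives (T2). A non-trivial element of $H$ fixes only one point, so its centralizer lies in $H$, which gives (T1).
\end{proof}

A maximal tree in $X^-$ defines a labelling of its edges by $P_0$, and the labels generate $P_0$. Let $T$ be the set of products of at most $2m$ labels. The number of edges is $O(q^{|\A|})$, so $|T|\leq q^{C_1}$ for large $q$, where $C_1=2m(|\A|+1)$.

A \emph{window} consists of a set $A\in\A$ and a path through chambers $(b,e_0),\dots,(b,e_n)$ and panels of types $v_1,\dots,v_n$, where $2\leq n\leq m$, such that:
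\begin{itemize}
\item the word $v_1\cdots v_n$ is reduced, and each $e_j-e_{j-1}\in E_{v_j}$ has non-zero parity;
\item $v_j\in A$ if and only if $j\in\{1,n\}$.
\end{itemize}
For $\xi\in\{1,\dots,q\}$, replace the $A$-colour of $e_1,\dots,e_{n-1}$ by $\xi$. This gives $q$ paths with the same endpoints. Let $g_1,\dots,g_q\in T$ be their labels.

\begin{lemma}\label{lem:free}
For every window, the tuple $(g_1,\dots,g_q)$ is free in $P_0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the graph product of the groups $E_v$ over $L$, with standard subgroups $\Lambda_J$. Send a path from $(b,e)$ to $(b',e')$ through a vertex of type $\tau$ to $e'-e\in E_\tau\leq\Lambda$. This respects homotopy and defines a homomorphism $P_0\to\pi_1X\to\Lambda$. The $\xi$-th path is sent to $a_\xi ua'_\xi$. Here the $a_\xi\in E_{v_1}$ are distinct, the $a'_\xi\in E_{v_n}$ are distinct, and $u$ is a reduced word of type $v_2\cdots v_{n-1}$ that does not depend on $\xi$.

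A non-trivial reduced loop made of these paths is sent, up to its first and last terms, to an alternating product of non-trivial elements of $uE_{v_n}u^{-1}$ and $E_{v_1}$. So it suffices to see that these two subgroups generate their free product. If $v_1\neq v_n$, use the retraction $\Lambda\to E_{v_1}*E_{v_n}$. If $v_1=v_n=v$, then $u\in\Lambda_{V\setminus v}\setminus\Lambda_{\Lk(v)}$, because $v_1\cdots v_n$ is reduced. We conclude by normal forms in $\Lambda=\Lambda_{V\setminus v}*_{\Lambda_{\Lk(v)}}(\Lambda_{\Lk(v)}\times E_v)$.
\end{proof}

Apply Corollary \ref{cor:gap} to $P_0$, and then Lemma \ref{lem:absorb} to the image of $H$. We obtain an $F$-tame quotient $P$ of $H$ such that, with $\kappa=q^{-\alpha}$,
\begin{equation}\label{eq:gap}
\Big\|\frac1q\sum_{\xi=1}^q g_\xi\Big\|\leq\kappa
\end{equation}
for every window, in every unitary $P$-module without non-zero invariant vectors. Here $\alpha$ depends only on $L$. In particular $P$ has property (T), and \eqref{eq:gap} holds in $\ell^2(Q)$ for every infinite quotient $Q$ of $P$.

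\subsection{Filling a cycle}

Let $Q$ and $z$ be as in (i). Represent $z$ by a cycle $\sum z_\sigma\sigma$ in the $Q$-cover $B_Q$ of $B$. Choose a finite, connected, purely $k$-dimensional subcomplex $Z\subset B_Q$ that carries it.

Let $R$ be a large integer and put $N=C_2R$. The constant $C_2$ is so large that the lengths of order $R$ in the proofs of Lemmas \ref{lem:standard} and \ref{lem:separate} are all less than $N/100$. The Tits representation embeds $W$ in $\mathrm{GL}_{|V|}(\Z)$, and an element of length $n$ has entries of size at most $3^n$. So the congruence subgroup $\Gamma\leq W$ of level $3^N+2$ has no non-trivial element of length at most $N$. Put
\[\bW=W\Big/\bigcap_{J\subset V}r_J^{-1}(\Gamma),\qquad\text{so that}\qquad|\bW|\leq\exp(C_3R).\]
Since $r_Jr_{J'}=r_{J\cap J'}$, the maps $r_J$ descend to $1$-Lipschitz retractions of $\bW$ onto the images $\bW_J$. Hence $\bW_J\cap\bW_{J'}=\bW_{J\cap J'}$, and the parity map $W\to(\Z/2)^V$ and the sign character factor through $\bW$. For $i\in I$ put $O_i=\bW_{V\setminus i}$. We record three further consequences.

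\begin{enumerate}[label=(W\arabic*)]
\item If $g$ is within distance $n$ of each of $\bW_{J_1},\dots,\bW_{J_t}$, then it is within $2tn$ of their intersection. Indeed $d(g,r_{J_j}g)\leq2n$ for all $j$, so $d(g,r_{J_1}\cdots r_{J_t}g)\leq2tn$.
\item If $g\in W$ has length at most $N/2$ and maps into $\bW_J$, then $g\in W_J$. Indeed $g^{-1}r_J(g)$ has length at most $N$ and dies in $\bW$.
\item The coset $g\bW_J$ meets $O_i$ if and only if $r_{V\setminus i}(g)^{-1}g\in\bW_J$. Indeed this element lies in $O_ig$ and depends only on $O_ig$. The same holds in $W$.
\end{enumerate}

Let $D=\bW\setminus\bigcup_{i\in I}O_i$ and $\Y=D\times Z^{(k)}$. For every subset $J\subset V$ define
\[(g,\sigma)\sim_J(g',\sigma')\iff g\bW_J=g'\bW_J,\ \text{ and }\sigma_i=\sigma_i'\text{ whenever }g\bW_J\cap O_i=\emptyset.\]
Restricting to simplices makes $\Y$ a chamber system. It consists of one copy of $D$ for each $k$-simplex of $Z$, glued along the boundaries of the holes $O_i$ in the pattern of $Z$. Explicitly, let $\tau$ be a simplex and put $\tau'=\{i\in\tau\cap I:gs_i\in O_i\}$. Then the $\tau$-class of $(g,\sigma)$ is
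\begin{equation}\label{eq:class}
g\bW_{\tau\setminus\tau'}\times\{\sigma':\sigma'_i=\sigma_i\text{ for all }i\in I\setminus\tau'\}.
\end{equation}
It follows that $(g,\sigma)\mapsto\sgn(g)z_\sigma$ is balanced. With $w_I=\prod_{i\in I}s_i$, the set $o'=\{w_I\}\times Z^{(k)}$ is an $I$-class whose link is the subdivision of $Z$. By Lemma \ref{lem:balanced},
\begin{equation}\label{eq:bounds}
z\text{ bounds in }|\Y|\setminus\{o'\}.
\end{equation}

Let $Y$ be the graph with vertex set $\Y$ and two kinds of edges. A \emph{horizontal} edge, of type $\{v\}$, joins $(g,\sigma)$ to $(gs_v,\sigma)$. A \emph{vertical} edge, of type $\tau=\{i:\sigma_i\neq\sigma_i'\}$, joins $(g,\sigma)$ to $(g,\sigma')$ if $gs_i\in O_i$ for all $i\in\tau$. We view an edge as the path in $|\Y|$ through the vertex of its type. By \eqref{eq:class}, every path in $|\Y|$ between chambers is homotopic to a path in $Y$.

Let $\tD$ be a component of the preimage of $D$ in the Cayley graph of $W$. An edge that leaves $\tD$ has some type $i\in I$ and ends over $O_i$. We call its wall a \emph{boundary wall}. All vertices touching that wall from the far side lie over $O_i$, so $\tD$ does not cross it. Thus $\tD$ is an intersection of half-spaces, and is convex.

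\begin{lemma}\label{lem:walls}
Let $g\in\tD$ and $1\leq n\leq N/100$. Consider a set of boundary walls, each touched by a vertex of $\tD$ within distance $n$ of $g$. These walls have distinct types. The vertices of $\tD$ touching all of them form a non-empty convex set at distance at most $(k+1)n$ from $g$.
\end{lemma}

\begin{proof}
Let $\w_1,\w_2$ be such walls, of types $i,j$, touched by $g_1,g_2\in\tD$ near $g$. If $i=j$, then $g_1s_i$ and $g_2s_i$ lie in one coset of $W_{V\setminus i}$ by (W2). So $\w_1$ separates $g_2s_i$ from $g_2$, and $\w_1=\w_2$. If $i\neq j$, then by (W1) some $u$ within $4(n+1)$ of $g$ lies over $O_i\cap O_j$, and $u\in g_1s_iW_{V\setminus i}\cap g_2s_jW_{V\setminus j}$ by (W2). The vertices $g,g_1s_i,g_2s_j,u$ lie in four different quadrants, so the walls cross.

By Helly's property, some vertex of $\tD$ touches all the walls. By Helly's property again, a wall that separates $g$ from the set of all such vertices separates $g$ from the vertices of $\tD$ touching one of the given walls. There are at most $(k+1)n$ such walls.
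\end{proof}

\begin{lemma}\label{lem:standard}
A path of length $n\leq2R$ in $Y$ is homotopic in $|\Y|$, relative to its endpoints, to a \emph{standard path} of length at most $(2k+3)n+1$. This consists of two horizontal legs spelling reduced words, joined by at most one vertical edge, and its vertices in any $J$-class are consecutive. If the given path is closed, it is null-homotopic.
\end{lemma}

\begin{proof}
Lift the first coordinate to $\tD$, so that the path runs from $(g,\sigma)$ to $(g',\sigma')$. A vertical edge of type $\tau$ occurs at a vertex touching boundary walls $\w_i$, $i\in\tau$. By Lemma \ref{lem:walls}, $\w_i$ depends only on $i$. We can slide the vertical edge along any edge of $\tD$ whose endpoints touch these walls. Indeed the type $v$ of such an edge is adjacent to all of $\tau$, so the four chambers involved lie in one $(\tau\cup\{v\})$-class. Also, horizontal paths with the same endpoints in $\tD$ are homotopic, by convexity.

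By Lemma \ref{lem:walls} we can slide all vertical edges to one vertex and merge them into one edge, of type $\tau=\{i:\sigma_i\neq\sigma_i'\}$. Let $D_\tau$ be the set of vertices of $\tD$ touching all $\w_i$, $i\in\tau$. Slide the edge to the gate $a$ of $g$ in $D_\tau$, and make both legs geodesic. As $d(g,a)\leq(k+1)n$, the length bound holds. For a closed path, $g=g'=a$ and $\tau=\emptyset$.

By (W2) and convexity, a $J$-class meets each leg in an interval. Suppose that it contains $(u,\sigma)$ on the first leg and $(u',\sigma')$ on the second. Then $uW_J=u'W_J$, and the image of this coset meets $O_i$ for each $i\in\tau$. Apply (W3) and (W2) to $(as_i)^{-1}u$. We find that $uW_J$ meets $as_iW_{V\setminus i}$, so it crosses $\w_i$. By Helly's property $uW_J$ meets $D_\tau$. It therefore contains the gate of $u$ in $D_\tau$, which is $a$. So the class contains the whole subpath between the two chambers.
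\end{proof}

A \emph{region} is a pair consisting of a set $A\in\A$ and a $(V\setminus A)$-class. The next lemma says that a few regions determine the position of a chamber.

\begin{lemma}\label{lem:separate}
Let $v\neq w$ be non-adjacent, let $y,y'\in\Y$, and let $1\leq n\leq R$. Suppose that for each $A\in\A$ meeting $\{v,w\}$, the $A$-region of $y$ contains a chamber $y_A$ with $d(y_A,y')\leq n$. Then $d(y,y')\leq C_4n$.
\end{lemma}

\begin{proof}
Write $y=(g,\sigma)$, $y'=(g',\sigma')$ and $y_A=(g_A,\sigma^A)$, and let $\tau$ be the simplex \eqref{eq:simplex}. By (W1) applied to $g^{-1}g'$, we have $d(g,g')\leq n_1:=2|\A|n+k+1$ in $\bW$. Lift $g'$ to $\tD$, lift the $g_A$ along the given short paths, and lift $g$ to an element of $W$ within $n_1$ of $g'$. We keep the same names. By (W2), $g_A\in gW_{V\setminus A}$.

So the gate $a$ of $g$ in $\tD$ lies in each $gW_{V\setminus A}$, and hence in $gW_\tau$. If $a\neq g$, then the first edge from $a$ towards $g$ leaves $\tD$. Then $as_i$ lies over $O_i$ and $g\in as_iW_{\tau\setminus i}$, for some $i$. This is impossible, as $g$ lies over $D$. Thus $g\in\tD$.

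Suppose that $\sigma_i\neq\sigma_i'$. If $\sigma^A_i\neq\sigma'_i$ for some $A$, then the path from $y'$ to $y_A$ touches a boundary wall of type $i$. Otherwise $\sigma_i^A\neq\sigma_i$ for all $A$, so each $g\bW_{V\setminus A}$ meets $O_i$. By (W3) so does $g\bW_\tau$, and then $g$ itself touches a boundary wall of type $i$. By Lemma \ref{lem:walls}, one vertex of $\tD$ within $(k+1)(n+n_1)$ of $g$ touches boundary walls of all these types $i$. We can go from $y$ to $y'$ through a vertical edge at that vertex.
\end{proof}

\subsection{Random colourings}

For each $A$ disjoint from $I$, the chambers of $o'$ lie in a single $A$-region. Give these regions the colour $0$. Give all other regions independent uniform colours in $\{1,\dots,q\}$. Define
\[\psi\colon\Y\to B^{(k)}\times E\]
by sending $(g,\sigma)$ to the image of $\sigma$ in $B$, the parities of $g$, and the colours of the regions of $(g,\sigma)$. Chambers that are $\tau$-equivalent have the same $A$-region when $A\cap\tau=\emptyset$. So $\psi$ preserves each $\sim_\tau$ and induces a simplicial map $|\Y|\to X$.

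If $\psi(g,\sigma)\in o$, then $g\in\bigcap_{v\notin I}\bW_{V\setminus v}=\bW_I$, and so $g=w_I$. Hence $\psi^{-1}(o)=\{o'\}$. The composite $Z=\Lk(o')\to\Lk(o)\to B$ is the restriction of the covering map $B_Q\to B$.

Pull back the labels of $X^-$ and map them to $Q$. Loops in $Z$ get trivial labels. So we can label an edge of $Y$ through $o'$ by any path in $\Lk(o')$ with the same endpoints, and labels of paths in $Y$ are then invariant under homotopy in $|\Y|$. The label of a path in $\Lk(o)$ depends only on its endpoints and on the homotopy class of its image in $B$. Consequently the label of every edge of $Y$ is determined by the colours at its two endpoints.

\begin{lemma}\label{lem:R}
For large $q$, this random labelling satisfies the hypotheses of Theorem \ref{thm:random}, with a constant $C$ that depends only on $L$.
\end{lemma}

\begin{proof}
(R1) follows from Lemma \ref{lem:standard}. Edges that avoid $o'$ have labels in $T$. A geodesic has at most one edge through $o'$, and its label lies in a finite set independent of $R$. This gives (R2).

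For (R3), let $x,y,x',y',n$ be as in its second part. Replace a geodesic from $x$ to $y$ by a standard path $\gamma$. Its legs contain at least $d(x,y)/m-3$ blocks of length $m$ with disjoint interiors. Each block has a chamber $y_*$ such that two non-adjacent letters $v\neq w$ both occur on each side of $y_*$ within the block. If $C>C_4+2k+4$, then $d(y_*,x')>C_4n$. By Lemma \ref{lem:separate} there is a set $A$ meeting $\{v,w\}$ such that the $A$-region of $y_*$ misses the ball of radius $n$ about $x'$. Select one such region for each block.

A letter of $A$ occurs on each side of $y_*$. So by Lemma \ref{lem:standard} the selected region meets $\gamma$ only in an interval in the interior of its block. This interval, together with the two adjacent edges, is mapped by $\psi$ to a window. The selected regions are distinct, and we discard the at most $|\A|$ of them that have colour $0$.

Condition on the colours of all regions other than the $t$ remaining selected ones. This determines $h(x',y')$, and
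\[h(x,y)=a_0\,g^{(1)}_{\xi_1}\,a_1\cdots g^{(t)}_{\xi_t}\,a_t,\qquad t\geq d(x,y)/m-3-|\A|.\]
Here the $a_j$ are constant, each $g^{(j)}$ is the tuple of a window, and the $\xi_j$ are independent and uniform. By \eqref{eq:gap} the conditional expectation has norm at most $\kappa^t$. Averaging gives the second part of (R3) when $C\geq m+3+|\A|$. The first part is proved in the same way, taking $A=\{v\}$.

Take also $C\geq C_1/\alpha$, so that $|T|\leq\kappa^{-C}$. Now $\eps=\eps(C)$ depends only on $L$. We choose $q$ so large that $\kappa^{-\eps}>\exp(C_3)$ and, for later use, $|V|\kappa^{1/C}<1$. Then $|\Y|\leq|Z^{(k)}|\exp(C_3R)\leq\kappa^{-\eps R}$ for large $R$.
\end{proof}

\subsection{End of the proof}

\emph{(i)} By Lemma \ref{lem:R} and Theorem \ref{thm:random}, for large $R$ and some colouring, killing the labels of the closed paths of $Y$ gives an $F'$-tame quotient $\overline Q$. Every loop in $|\Y|\setminus\{o'\}$ then has trivial label in $\overline Q$. So the map $|\Y|\setminus\{o'\}\to\widehat X$ given by $\psi$ lifts to the $\overline Q$-cover of $\widehat X$. As $Z$ is connected, we may choose the lift compatibly with $Z\subset B_Q\to B_{\overline Q}$. By \eqref{eq:bounds}, $z$ dies in $H_k(\widehat X;\Z\overline Q)$, and therefore in $H_k(P;\Z\overline Q)$.

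\medskip

\emph{(ii)} For $U=\Z$, form $\Y$ and $\psi$ with $Z=B$ and any colouring. By \eqref{eq:bounds}, every $k$-cycle of $B$ bounds in $\widehat X$. This also covers trivial unitary modules, so let $U$ be unitary without non-zero invariant vectors. Let $z=\sum z_bb$ be a $k$-cycle of $B$ with coefficients in $U$.

Form $\Y$ and the random map $\psi$ with $Z=B$, with $W$ in place of $\bW$, and with the component $\tD$ containing $w_I$ in place of $D$. The arguments above apply with $N=\infty$. Let $y=(g,b)$ be a chamber, and put $n=d(w_I,g)$. Transport $\sgn(g)z_b$ along the image of a horizontal geodesic from $(w_I,b)$ to $y$. Let $\zeta_y$ be the random function on the chambers of $X$ that takes this value at $\psi(y)$ and vanishes elsewhere.

The conditioning in the proof of Lemma \ref{lem:R} fixes both endpoints of the image path, so \eqref{eq:gap} gives $\|\Ex\zeta_y\|\leq\kappa^{n/C-C}\|z_b\|$. There are at most $|V|^n$ elements $g$ for each $n$. Hence $\zeta=\sum_y\Ex\zeta_y$ converges absolutely.

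For every colouring, the transported values cancel on each panel of $\Y$. For a panel $\{g,gs_v\}\times\{b\}$ this is due to the signs. Any other panel lies on a boundary wall, and by Lemma \ref{lem:walls} that wall is touched by $w_I$. Sliding the panel to $w_I$ reduces the claim to $\partial z=0$. So $\zeta$ is balanced. Since $\psi^{-1}(o)=\{o'\}$, the restriction of $\zeta$ to $o$ projects to $\pm z$ in $B$. By Lemma \ref{lem:balanced}, $z$ dies in $H_k(\widehat X;U)$, and therefore in $H_k(P;U)$. This completes the proof of Theorem \ref{thm:step}. \qed

\section{Applications}\label{s:app}

\subsection{Limits of type $\FP_\infty$}

Consider the following game, which starts from a group $G_0\in\HH$. In each round the first player replaces the current group by any quotient in $\HH$, and names a finite subset $F$ of that quotient. The second player then passes to an $F$-tame quotient. The outcome is the direct limit $G$ of the resulting sequence $G_0\to G_1\to\cdots$. It is not virtually cyclic, since otherwise it would be finitely presented and so equal to some $G_i$.

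\begin{theorem}[Theorem \ref{D}]\label{thm:game}
The second player has a strategy that ensures the following.
\begin{enumerate}[label=(\roman*)]
\item $G$ is of type $\FP_\infty$.
\item $H_k(G;\Z)=H_k(G;U)=H^k(G;U)=0$ for all $k\geq1$ and all unitary $G$-modules $U$.
\item If all $G_i$ are torsion-free, then $G$ has infinite cohomological dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
In odd rounds, apply Theorem \ref{thm:step} to the current group, using each $k\geq1$ infinitely often. Each such move $H\to P$, together with a term $G_n$ not before $P$ and a class $z\in H_k(H;\Z G_n)$, defines a task. Only countably many tasks appear in each round, so we can schedule them in such a way that each is treated in some even round. To treat a task, apply Theorem \ref{thm:step}(i) to the current group $Q$ and the image of $z$ in $H_k(H;\Z Q)$.

Since $H_k(H;\Z G)=\varinjlim H_k(H;\Z G_n)$, the map $H_k(H;\Z G)\to H_k(P;\Z G)$ is zero for each move of degree $k$. So (i) follows from Lemma \ref{lem:limit}.

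Homology commutes with direct limits of groups, so Theorem \ref{thm:step}(ii) gives the vanishing of homology in (ii). Take a resolution $F_*$ of $\Z$ by finitely generated free $\Z G$-modules. The complex of Hilbert spaces $F_*\otimes_GU$ is exact in positive degrees. Its last differential has closed range, because $G$ has property (T). So the adjoint complex, which computes $H^*(G;U)$, is exact in positive degrees too.

For (iii), suppose that the dimension is finite. Then $\Z$ has a finite resolution by finitely generated projective $\Z G$-modules. Each of these is given by an idempotent matrix, so it is induced from some $\Z G_i$. It is therefore stably free, since $\widetilde K_0(\Z G_i)=0$ for torsion-free hyperbolic groups \cite{BLR}. Thus we may take $F_*$ to be of finite length. As $G$ is acyclic, $\sum_k(-1)^k\operatorname{rank}F_k=1$. But $F_*\otimes_G\ell^2(G)$ has trivial reduced homology in all degrees, by (ii) and because $G$ is infinite. Taking von Neumann dimensions, the same sum is $0$, a contradiction.
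\end{proof}

\begin{corollary}[Theorem \ref{C}]\label{cor:generic}
Let $\mathcal X$ be the closure of the torsion-free groups of $\HH$ in the space of marked groups on $n\geq2$ generators. The groups of type $\FP_\infty$ and infinite cohomological dimension are comeagre in $\mathcal X$.
\end{corollary}

\begin{proof}
It suffices to give a winning strategy for the second player in the Banach--Mazur game on $\mathcal X$. The open set chosen by the first player in round $i$ contains a torsion-free group $Q\in\HH$. For some finite $F\subset Q\setminus\{1\}$, it contains all quotients of $Q$ in $\mathcal X$ in which $F$ survives. Let $Q'$ be the $F$-tame quotient prescribed by Theorem \ref{thm:game}. Reply with the set of quotients of $Q'$ in $\mathcal X$ in which $F$ and all non-trivial elements of $Q'$ of length at most $i$ survive. This set contains $Q'$, and is open because $Q'$ is finitely presented. The only possible point in the intersection of all the chosen sets is the direct limit.
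\end{proof}

\subsection{Torsion groups and Tarski monsters}

\begin{theorem}[Theorems \ref{A} and \ref{B}]\label{thm:monsters}
Let $G_0$ be a torsion-free non-elementary hyperbolic group. For each of the following conditions, $G_0$ has continuum many pairwise non-isomorphic infinite simple quotients $G$ that satisfy it, as well as Theorem \ref{thm:game}(i) and (ii).
\begin{enumerate}[label=(\alph*)]
\item Every proper subgroup of $G$ is a finite cyclic $p$-group.
\item $G$ is torsion-free of infinite cohomological dimension, and every proper subgroup is cyclic.
\end{enumerate}
\end{theorem}

\begin{proof}
The second player follows Theorem \ref{thm:game}, and the first follows the classical scheme of \cite{Ols}. Enumerate the pairs $(x,y)$ of elements of $G_0$. The first player keeps a growing finite set $F$, and in round $i$ treats the $i$-th pair as follows.
\begin{enumerate}
\item Add $x$ to $F$. In case (a), use Lemma \ref{lem:torsion} to give $x$ finite order.
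\item If $x$ and $y$ do not commute in the current group, use Lemma \ref{lem:absorb} to make them generate.
\item Apply Lemma \ref{lem:absorb} to a proper non-abelian subgroup, to find an $F$-tame quotient that kills some $g\neq1$. Either pass to this quotient, or stay in the current group and add $g$ to $F$.
\end{enumerate}

Any two non-commuting elements of $G$ generate $G$. So a proper non-trivial subgroup is abelian, and lies in $C_G(x)$ for some $x\neq1$. Once $x$ has been treated, (T1) holds for $x$ at every later step. Hence $C_G(x)$ is the image of some $C_{G_i}(x)$. This group is cyclic, and in case (a) it is a finite $p$-group. In case (b) all steps are tame, so all $G_i$ are torsion-free and Theorem \ref{thm:game}(iii) applies.

A proper non-trivial normal subgroup would be cyclic, so the centralizer of its generator would be a cyclic subgroup of finite index. As $G$ is not virtually cyclic, it is infinite and simple.

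Non-trivial elements of $F$ are never killed. So different sequences of choices in step 3 give different kernels of $G_0\to G$. There are only countably many homomorphisms from $G_0$ to a given countable group, and therefore continuum many isomorphism types occur.
\end{proof}

\end{document}
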